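# Multifractality of diluted systems beyond perturbation theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study diluted systems whose bond energy depends on the difference of two continuous variables. Field theory predicts that, at the percolation threshold, the cumulants of these variables scale with the noise exponents $\psi_l$ of the random resistor network, which are known to two-loop order. We bound the low-temperature cumulants by moments of the current distribution, on any graph and to all orders in the anharmonicity. For critical site percolation on the triangular lattice we then prove that there are infinitely many distinct exponents. We also obtain their exact large-order behavior, $\psi_l-1=l^{-4\nu/\phi+o(1)}$, where $\phi$ is the resistance exponent. For uniformly convex bond energies on this lattice we prove that the moments obey gap scaling at every temperature.

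---

A current driven through a critical percolation cluster is spread so unevenly that each moment of its distribution is believed to have its own exponent [1,2]. Stenull [3] argued that this multifractality also governs thermal fluctuations in a wide family of diluted systems, among them the $x$-$y$ model. In this note we prove multifractality in two dimensions and determine the tail of the spectrum exactly.

The systems in question have Boltzmann weight $e^{-H/T}$, with
$$H=\sum_b U(\vartheta_b),\qquad U(\vartheta)=\tfrac12\vartheta^2+\sum_{k\ge2}a_k\vartheta^{2k}.\tag{1}$$
Here $\vartheta_b$ is the difference of the site variables across the occupied bond $b$. The series converges near $0$, which is the only global minimum of $U$ up to periods. A nonperiodic $U$ is assumed to grow at least linearly.

Let $x,x'$ be sites of one finite cluster. Let $i_b$ be the current in $b$ when all bonds are unit resistors and a unit current flows from $x$ to $x'$. We compare
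$$\kappa_l=\lim_{T\to0}T^{1-2l}\langle\vartheta_{x,x'}^{2l}\rangle_c\qquad\text{and}\qquad \mathcal M_q=\sum_b|i_b|^q .\tag{2}$$
The limit $T\to0$ is needed to include periodic $U$, for which $\vartheta_{x,x'}=\vartheta_x-\vartheta_{x'}$ is bounded. Note that $|i_b|\le1$ and that $\mathcal M_2$ is the resistance $R$.

We place the terminals a distance $L$ apart along an axis of a torus of side $10L$. We write $\{\cdots\}$ for the average over critical configurations in which they are connected, and define
$$\chi_l=\nu\limsup_{L\to\infty}\frac{\ln|\{\kappa_l\}|}{\ln L},\qquad \psi_l=\nu\limsup_{L\to\infty}\frac{\ln\{\mathcal M_{2l}\}}{\ln L}.\tag{3}$$
Here $\nu$ is the correlation length exponent, equal to $4/3$ in two dimensions. The second definition applies to all real $l>0$.

Earlier work gives the following picture. The $\psi_l$ are known to first [4] and second [5] order in $\varepsilon=6-d$. Extending Ref. [6], Ref. [3] obtained $\chi_l=\psi_l$ from single operator insertions in a replica field theory, and left the scaling of the moments open. Blumenfeld *et al.* [7] showed that $\psi_l$ is convex and nonincreasing, and identified $\psi_\infty=1$ with the singly connected bonds [8]. In the hierarchical model of Ref. [2] this limit is approached exponentially. Recently Đanković, Markering, Miller and Yuan [9] proved that the resistance exponent $\phi=\psi_1$ exists in two dimensions. We know of no proof that the higher exponents differ from one another, and of no exact result for their approach to $1$.

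We prove three statements.

**(I)** On every finite connected graph, with $C$ depending only on $l$ and $U$,
$$|\kappa_l|\le C\,[\ln(2+R)]^{C}\,\mathcal M_{l+1}.\tag{4}$$
In every dimension,
$$\psi_l\le\chi_l\le\psi_{(l+1)/2}.\tag{5}$$
The upper bound holds for all $U$. Given $a_2,\dots,a_{l-1}$, the lower bound fails for at most one value of $a_l$. We call $U$ *generic* if no $a_l$ takes its exceptional value.

**(II)** For critical site percolation on the triangular lattice, $\psi_l>1$ for all $l>0$, and
$$\boxed{\;\psi_l-1=l^{-\theta+o(1)}\quad(l\to\infty),\qquad \theta=\frac{4\nu}{\phi}.\;}\tag{6}$$
This remains true if $\psi_l$ is defined with $\liminf$. For generic $U$, Eq. (5) shows that also $\chi_l>1$ and $\chi_l-1=l^{-\theta+o(1)}$.

**(III)** On the same lattice, if $0<c\le U''(\vartheta)\le C(1+|\vartheta|)^C$, then at every $T>0$
$$\{\langle\vartheta_{x,x'}^{2l}\rangle\}=L^{l\phi/\nu+o(1)}.\tag{7}$$

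By (II), both families in Eq. (3) contain infinitely many distinct exponents. Since $\psi_l$ is convex by Hölder's inequality, it is strictly decreasing. The numerical value $\phi/\nu\simeq0.9826$ [10] gives $\theta\simeq4.07$.

***Cumulants and currents.***—Let $Y$ be the orthogonal projection of bond functions onto gradients. For a gradient $\eta=(\vartheta_b)$ we have $\vartheta_{x,x'}=(i,\eta)$. Laplace's method gives $\kappa_l=F^{(2l)}(0)$, where
$$F(h)=\max_{\eta=Y\eta}\Big[h\,(i,\eta)-\sum_bU(\eta_b)\Big]\tag{8}$$
and the maximum is the local one near $\eta=0$. In this section $\lesssim$ hides constants and powers of $\ln(2+R)$.

We begin with a linear network with conductances $1+z_b$, where $\|z\|_\infty\le\frac12$. Its bond voltages at unit current are $e(z)=\sum_k(-Yz)^ki$. Let $\Gamma_k$ be the symmetric multilinear map with $\Gamma_k(z,\dots,z)=(-Yz)^ki$. We claim that
$$\|\Gamma_k(z_1,\dots,z_k)\|_p\lesssim\prod_j\|z_j\|_{p_j}\qquad\text{if}\quad \frac1p=\sum_j\frac1{p_j}\le\frac12 .\tag{9}$$

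Consider first $p=\infty$. For real $z$ no bond current exceeds $1$, so $|e_b(tz)|\le2$ for $-1\le t\le1$. The terms of degree greater than $n$ in $t$ sum to at most $2^{-n}\sqrt R$. Hence the Taylor polynomial of degree $n=k+\lceil\log_2(2+R)\rceil$ is bounded by $3$ on $[-1,1]$. Markov's inequality for polynomials, $\|P'\|_\infty\le n^2\|P\|_\infty$, bounds its $k$th coefficient by $3n^{2k}$. Polarization gives Eq. (9) for $p=\infty$.

Next take $p=p_1=2$. Write $\Gamma_k$ as an average over the orderings of the factors $-Yz_j$, and sum first over the orderings of those to the right of $z_1$. This produces a lower $\Gamma_{k'}$, which is bounded in $\ell^\infty$. The factors to the left are bounded on $\ell^2$, so Eq. (9) holds in this case too. The remaining cases follow by symmetry and multilinear Riesz–Thorin interpolation.

The maximizer in Eq. (8) satisfies $YU'(\eta)=hi$. Equivalently,
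$$\eta=h\,e(z),\qquad z=\sum_{k\ge2}2k\,a_k\,\eta^{2k-2}.$$
Expand $\eta=\sum_{m\ \mathrm{odd}}h^m\eta_m$, with $\eta_1=i$, and give $\eta_m$ the weight $w_m=(m+1)/2$. We show by induction that
$$\|\eta_m\|_p^p\lesssim\mathcal M_{p\,w_m}\qquad(2\le p<\infty).\tag{10}$$
For $m\ge3$, $\eta_m$ is a linear combination of terms $\Gamma_k(z_1,\dots,z_k)$. Each $z_j$ is a product of at least two factors $\eta_{m'}$, and the indices $m'$ of all the factors sum to $m-1$. Their total weight $W$ is therefore at least $(m-1)/2+1=w_m$. Apply Eq. (9) and Hölder's inequality, with exponent $pW/w_{m'}$ for $\eta_{m'}$. The $\ell^p$ norm of the term is $\lesssim\mathcal M_{pW}^{1/p}\le\mathcal M_{pw_m}^{1/p}$, as required.

For $l=1$ we have $\kappa_1=R$, so let $l\ge2$. By stationarity, dropping all $\eta_m$ with $m>l$ changes Eq. (8) only by $O(h^{2l+2})$. This is Wigner's $2n+1$ rule. Thus $\kappa_l$ is a linear combination of sums
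$$\sum_b(\eta_{m_1}\cdots\eta_{m_k})_b,\qquad k\ge2,\quad m_j\le l,\quad \sum_jm_j=2l.$$
The total weight is $W=l+k/2\ge l+1\ge2w_{m_j}$. Hölder's inequality with exponents $W/w_{m_j}\ge2$ bounds each sum by $\lesssim\mathcal M_W\le\mathcal M_{l+1}$. This proves Eq. (4). Since $R\le CL^d$, it also proves the upper bound in Eq. (5).

The retained $\eta_m$ do not involve $a_l$. Hence
$$\kappa_l=-(2l)!\,a_l\,\mathcal M_{2l}+(\text{terms involving only }a_2,\dots,a_{l-1}).\tag{11}$$
If two values of $a_l$ gave $\chi_l<\psi_l$, subtracting the two averages would contradict Eq. (3). This completes the proof of (I).

The first two cases are
$$\kappa_2=-24a_2\mathcal M_4,\qquad \kappa_3=720\,\big(8a_2^2\|Yi^3\|_2^2-a_3\mathcal M_6\big).$$
The former is the known link between weak nonlinearity and noise [11]. As $\|Yi^3\|_2^2\le\mathcal M_6$, generic $U$ have $\chi_l=\psi_l$ for $l\le3$. Also, $\|Yi^3\|_2^2$ is at least the number of singly connected bonds. A quartic $U$ therefore has a growing sixth cumulant, which the amplitude rule $A_l\sim a_l$ of Ref. [3] misses.

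***Percolation input.***—From now on each site of the triangular lattice is open with probability $\frac12$, and a bond is occupied when both its ends are open. Let $|z|$ be the distance from a given site $o$, in the maximum norm of the lattice coordinates. A *crossing*, or *arm*, of the annulus $A(r,r')=\{r\le|z|\le r'\}$ is a path in it joining its two boundaries. Let $\pi_1(r,r')$ be the probability of one open arm, and $\pi_{2k}(r,r')$ that of $2k$ disjoint arms, alternately open and closed. For $k\ge2$ the latter event says that the annulus has at least $k$ distinct open crossing clusters.

We use four known results.

(P1) Up to bounded factors, $\pi_k(r,r')\pi_k(r',r'')$ equals $\pi_k(r,r'')$, and $\pi_k$ is unaffected by doubling a radius. The terminals are connected with probability of order $\pi_1(1,L)^2\ge L^{-C}$ [12].

(P2) For $k\ge2$, the probability that $k$ disjoint arms of prescribed colors, not all equal, cross $A(r,\lambda r)$ is $\lambda^{-(k^2-1)/12+o(1)}$ as $\lambda\to\infty$, uniformly in $r\ge k$ [13]. For $k$ open arms this is an upper bound [14]. The exponents for four, six and eight arms are $5/4$, $35/12$ and $21/4$.

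(P3) Requiring arms to be well separated and to land in prescribed places costs a bounded factor. So does continuing such arms through disjoint corridors of fixed shape [12]. The second step applies the FKG inequality with all sites outside the corridors held fixed, so further conditions may be imposed on those sites.

(P4) There are numbers $Q_r=r^{\zeta+o(1)}$, with $\frac34\le\zeta\le\frac43$, for which the following holds. Take the cluster of $m$th largest diameter in a box of side $r$. Divide its resistance metric by $Q_r$ and its positions by $r$. For each $m$ it converges in law, in the Gromov–Hausdorff sense and jointly with the positions, to a compact metric space mapped continuously into the plane. See Theorem 1.1, Corollary 1.2 and Sec. 1.4 of Ref. [9].

We verify $\zeta=\phi/\nu$ for our geometry in Eq. (21) below.

Let $\rho(r)$ be the resistance between the two boundaries of $A(r,2r)$. Call an open cluster of a box *large* if its diameter is at least a quarter of the side. Let $D(r)$ be the sum of the resistance diameters of the large clusters in a box of side $r$. The number of large clusters has exponential tails, by the Russo–Seymour–Welsh and BK inequalities, so $D(r)/Q_r$ is tight by (P4). We need three further facts, for $r$ running through powers of two:
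$$\frac{Q_{2r}}{Q_r}\to2^{\zeta},\qquad \frac{Q_r}{\rho(r)}\ \text{is tight},\qquad \sup_r\frac{\|D(r)\|_p}{Q_r}<\infty\ \ \text{for all }p<\infty.\tag{12}$$
The norms here refer to the percolation measure.

For the first, weight each cluster by a bounded continuous function of its shape scaled by $r$, supported on large clusters away from the boundary of the box. Consider the expected weighted distribution of the logarithm of the resistance diameter. It is the same in the box of side $r$ and in a box of side $2r$ containing it. By (P4) it converges to a nonzero finite measure after a shift by $\ln Q_r$, and also after a shift by $\ln Q_{2r}$. So $Q_{2r}/Q_r$ converges, and $Q_r=r^{\zeta+o(1)}$ fixes the limit.

For the second, with probability close to $1$ both $A(r,5r/4)$ and $A(7r/4,2r)$ have boundedly many disjoint open crossings. By Menger's theorem each then has a *cut* of bounded size, that is, a set of sites meeting every open crossing. By (P4), again with probability close to $1$, sites of different cuts are at resistance at least $cQ_r$. The conductance between two sets is at most the sum of the conductances between pairs of their sites, which gives the claim.

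For the third, cover a box of side $kr$ by its $O(k^2)$ sub-boxes of side $r$ on a grid of mesh $r/4$. Every bond of a large cluster lies in a large cluster of some sub-box. Rayleigh monotonicity and the triangle inequality bound $D(kr)$ by the sum of the $D$'s of the sub-boxes. These split into boundedly many families of independent variables, so Rosenthal's inequality [15] gives
$$\|D(kr)\|_p\le C_p\big(k^{2/p}\|D(r)\|_p+k^2\|D(r)\|_1\big).$$
Take $p\ge4$, so that $2/p<\zeta$. Fix a power of two $k$ with $C_pk^{2/p}Q_r/Q_{kr}\le\frac14$ for all large $r$. Tightness and Hölder's inequality give $\|D(r)\|_1\le C_\epsilon Q_r+\epsilon\|D(r)\|_p$ for any $\epsilon>0$. Hence
$$\frac{\|D(kr)\|_p}{Q_{kr}}\le\frac12\,\frac{\|D(r)\|_p}{Q_r}+C,$$
and Eq. (12) follows.

Finally, cover $A(r,2r)$ by the boxes of side $r/4$, on a grid of mesh $r/16$, that meet it. They lie in $A(r/2,4r)$. Let $D_r$ be the sum of their $D$'s, or a suitable constant if $r<16$. Every bond of the cluster of $o$ with an end in $A(r,2r)$ belongs to a large cluster of one of these boxes.

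***Flow lines.***—Fix a bond $b=\langle o,o'\rangle$ with $i_b\neq0$, and let $\ell$ be the distance from $o$ to the nearer terminal. Let $g$ be the potential of a unit current from $o$ to $o'$. Let $\omega(r)\le1$ be the oscillation of $g$ over the cluster sites with $|z|\ge r$. By reciprocity,
$$|i_b|=|g(x)-g(x')|\le\omega(r)\qquad(r\le\ell).$$
The current $\nabla g$ decomposes into weighted paths from $o$ to $o'$ along which $g$ decreases. We call them *lines*. The mass of the lines through a bond equals $|\nabla g|$ on that bond.

Fix an integer $n\ge5$ and then a large power of two $\lambda$. Put
$$N=\lceil20\sqrt n\,\rceil,\qquad \delta=\lambda^{-\zeta n-7N-12},\qquad r_j=r_0\lambda^j .$$
Choose the power of two $r_0$ so large that $Q_r$ increases and $Q_{\lambda r}\le2\lambda^\zeta Q_r$ for $r\ge r_0$. We use indices $0\le j<J$, with $J$ maximal subject to $16r_J\le\ell$. To each index belong the following objects.

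- The *block* $A_j=A(2r_j,r_{j+1})$ has $c_j$ open crossing clusters and resistance $\rho_j$ between its boundaries.
- The *layer* is $A(2r_j,2r_{j+1})$. The set $\Sigma_j$ consists of the levels of $g$ crossed by bonds with an end in this layer.
- $\Delta_j$ is the sum of $D_r$ over $2r_j\le r\le r_{j+1}$.

Two deterministic estimates will be used repeatedly.

(F1) *Suppose that, for almost every level $t$ in a set $S$, the lines crossing $t$ within $|z|\ge r_j$ have mass at most $\Phi$. Then $S\cap\Sigma_j$ has Lebesgue measure $|S\cap\Sigma_j|\le\Phi\Delta_j$.*

Take one of the large clusters counted in $\Delta_j$, and let $S'$ be the part of $S$ crossed by its bonds. The function $f=\int^g1_{S'}$ varies by $|S'|$ on it. Its energy there is at most $\sum|\nabla f||\nabla g|\le\Phi|S'|$. By Dirichlet's principle, $|S'|$ is at most $\Phi$ times the resistance diameter. Summing over the clusters proves (F1).

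(F2) *The lines that contain a crossing of $A_j$ along which $g$ drops by at most $a$ have mass $\mu\le a/\rho_j$.*

Choose one such crossing on each line and orient it outward. This gives a flow of strength $\mu$ across $A_j$. The mass it places on a bond is at most $|\nabla g|$, so its energy is at most $\mu a$. By Thomson's principle the energy is at least $\mu^2\rho_j$.

***Upper bound.***—The idea is that $\omega$ can stay nearly constant over many scales only if $b$ looks singly connected on those scales, or if extra arms are present. Call $j$ a *defect* in any of four cases.

1. *Leaky:* the integer parts of $-\delta^{-1}\ln\omega(r_j)$ and $-\delta^{-1}\ln\omega(r_{j+1})$ differ.
2. *Irregular:* $A_j$ has more than $N$ disjoint open crossings, or $\rho_j<Q_{r_j}/\lambda$, or $\Delta_j>\lambda Q_{r_{j+1}}$.
3. *Six-armed:* $c_k\ge3$ for all $j\le k<j+3n$.
4. *Eight-armed:* $c_k\ge4$ for all $j\le k<j+n$.

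For large $\lambda$,
$$|i_b|\le e^{-\delta\,\#\{\text{leaky indices}\}},\qquad P(j\text{ irregular})\le\lambda^{-30n}.\tag{13}$$
The first bound is immediate. In the second, the crossings are controlled by (P2) and $\Delta_j$ by the moments in Eq. (12). A small $\rho_j$ requires $\rho(r)<Q_r/\lambda$ in at least $\frac13\log_2\lambda$ disjoint annuli. These events are independent, and each has probability tending to $0$ as $\lambda\to\infty$.

*Step 1: two clusters in each block.* Let $[j_0,j_1]$ contain no leaky or irregular index. Rescale $g$ affinely, and the masses with it, so that its extreme values on $|z|\ge r_{j_0}$ are $0$ and $1$. Its oscillation on $|z|\ge r_{j_1+1}$ then exceeds $1-\delta$. By the maximum principle there are open paths $\gamma_-$ from $o'$ and $\gamma_+$ from $o$, both reaching radius $r_{j_1+1}$, with $g\le\delta$ on $\gamma_-$ and $g\ge1-\delta$ on $\gamma_+$.

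For $j_0+2\le j\le j_1$ we claim a Harnack inequality: if $z$ and $z'$ are connected within $A_j$, then
$$g(z')\le Kg(z),\qquad K=\lambda^{7(N+1)}.\tag{14}$$
Suppose not, and take a cut of $A_{j-1}$ with at most $N$ sites. Some interval $S=(a,\lambda^7a)$ between $g(z)$ and $g(z')$, with $a>0$, contains no value of $g$ on the cut. A line that crosses a level of $S$ within $|z|\ge r_j$ later meets the cut, necessarily at a value at most $a$. It then crosses $A_{j-2}$ with values in $[0,a]$. Since $S\subset\Sigma_j$, (F2) and (F1) give
$$\lambda^7-1\le\Delta_j/\rho_{j-2}\le8\lambda^{2+3\zeta}\le8\lambda^6,$$
which is false. The same argument applies to $1-g$.

Call a cluster of $A_j$ *low* if it meets $\gamma_-$ and *high* if it meets $\gamma_+$. By Eq. (14), $g\le K\delta$ on low clusters and $g\ge1-K\delta$ on high ones. As $K\delta<\frac12$, we obtain $c_j\ge2$.

Now suppose $c_j\le3$. A line that crosses a level $t$ within $|z|\ge r_{j+1}$ crosses $A_j$ once above $t$ and once below $t$. If $t\notin\Sigma_j$, the two crossings lie in different clusters, so one of these clusters is high or low. If $c_j=2$, this conclusion holds for every $t$. By (F2) such lines have mass at most $K\delta/\rho_j$. For $j<k\le\min(j+n,j_1)$,
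$$K\delta\,\Delta_k/\rho_j\le2^{n+1}K\delta\,\lambda^{2+\zeta(n+1)}\le1/\lambda .$$
For these $k$, (F1) therefore gives
$$|\Sigma_k\setminus\Sigma_j|\le1/\lambda\quad\text{if }c_j=3,\qquad |\Sigma_k|\le1/\lambda\quad\text{if }c_j=2.\tag{15}$$

*Step 2: four arms across many blocks.* Let $I$ be an interval of indices at distance more than $10n$ from all defects and from $0$ and $J$. We show that $\gamma_+$ and $\gamma_-$ are not connected within the annulus spanned by the blocks of $I$. That annulus then has four alternating arms.

Near $I$, consecutive blocks with $c_j=2$ are at most $3n$ apart. Mark a site $+$ if it lies on $\gamma_+$ or in a high cluster of such a block, and mark it $-$ in the analogous case. A connecting path would contain a segment from a $+$ site to a $-$ site with no marked site in between. This segment cannot cross a block with $c_j=2$, since every site of such a crossing is marked.

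Hence $\gamma_+$ and $\gamma_-$ would be connected within the layers $j',\dots,j''$, for two consecutive such blocks $j'<j''$. The sets $\Sigma_{j'},\dots,\Sigma_{j''}$ would then cover $(\delta,1-\delta)$.

Let $j$ be the last index before $j'$ with $c_j=2$, so that $j''-j\le6n$. Every $k\in(j,j'']$ is preceded, at distance at most $n$, by $j$ or by an index $k'>j$ with $c_{k'}\le3$. By Eq. (15), each set in the sequence $\Sigma_{j+1},\dots,\Sigma_{j''}$ adds at most $1/\lambda$ to the measure of the union of its predecessors. The total is at most $6n/\lambda<1-2\delta$, a contradiction.

*Step 3: summation.* Choose a maximal set of leaky or irregular defects at mutual distance at least $4n$. Enlarge it to a maximal such set $\mathcal F$ of defects of all types. Steps 1 and 2 show that the configuration has the following properties.

- Each maximal interval at distance more than $14n$ from $\mathcal F\cup\{0,J\}$ is crossed by four alternating arms.
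- Each remaining block has four alternating arms, unless it is within $4n+2$ of $0$ or of a leaky or irregular member of $\mathcal F$.
- Each member of type 2, 3 or 4 satisfies its defining event.

Fix $\mathcal F$ and the types of its members. On blocks where the third property demands six or eight arms, drop the four-arm requirement. The remaining events depend on disjoint sets of sites.

By (P1), their joint probability is at most $C(n,\lambda)\pi_4(1,\ell)$ times one factor for each member. Splitting the annulus near a member costs a constant depending only on $n$. A leaky or irregular member exempts at most $8n+5$ blocks, which costs at most $\lambda^{12n}$. We also attach to each leaky member the factor $e^{-q\delta}$ that it contributes to $|i_b|^q$ by Eq. (13). Up to the constant, the factors for the four types are
$$e^{-q\delta}\lambda^{12n},\qquad \lambda^{-18n},\qquad \lambda^{-3n(35/12-5/4)+o(1)},\qquad \lambda^{-n(21/4-5/4)+o(1)}.$$
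If $q\delta\ge\lambda$, each is at most $w=\lambda^{-4n+o(1)}$.

These events depend only on sites within $\ell/4$ of $o$. Connection of the terminals implies an open arm from each to distance $L/4$. Delete from these arm events the annuli of bounded ratio that meet this neighborhood of $o$. What remains is independent of the events above, and by (P1) has probability at most $C\pi_1(1,L)^2$. Summing over $\mathcal F$ and the types gives
$$\{|i_b|^q\}\le C\,\pi_4(1,\ell)\,(1+4w)^J .$$
There are $O(\ell)$ bonds at each distance $\ell$, and $J\le\ln\ell$. Thus $\{\mathcal M_q\}\le L^{3/4+4w+o(1)}$.

Choose $\lambda$ to be the largest power of two with $\lambda^{\zeta n+7N+13}\le q$. Then $w=q^{-4n/(\zeta n+7N+13)+o(1)}$ as $q\to\infty$. Since $n$ is arbitrary and $N=O(\sqrt n)$,
$$\psi_{q/2}-1\le q^{-4/\zeta+o(1)}.\tag{16}$$

***Lower bound.***—We now count sites that would be singly connected except for long bypasses, each of which diverts little current. Let $o$ be within $L/10$ of the midpoint of the terminals. Let $\lambda$ be the smallest power of two that exceeds a large constant and satisfies $\lambda^\zeta\ge q$. Define *slots* $A(s_j/4,4\lambda s_j)$ for $1\le j\le J$. Here $s_1$ is a large power of two, $s_{j+1}=2^{10}\lambda s_j$, and $J$ is maximal subject to $s_{J+1}\le L/10$.

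A *bypass* in the slot with $s=s_j$ is specified by three conditions, in which $K$ now denotes a large constant power of two.

1. Eight well separated arms cross $A(s,\lambda s)$, in the cyclic order $P_1,P^*_{12},P_2,P^*_{23},P_3,P^*_{34},P_4,P^*_{41}$. The starred arms are closed and the others are open.
2. The annulus $A'=A(4s,Ks)$ does not have five disjoint open crossings.
3. $\rho(\lambda s/8)\ge Q_{\lambda s}/K$.

Condition 1 has probability at least $c\,\pi_8(s,\lambda s)$. Given it, failure of condition 2 means nine arms in $A'$, which is unlikely for large $K$ by (P1) and (P2). Failure of condition 3 is unlikely by (P1) and Eq. (12). We may therefore fix $K$ so that all three hold with probability at least $c\,\pi_8(s,\lambda s)$, for every $\lambda\ge32K$. Excluding an extra arm to produce a small cut is a device from Ref. [16].

Using (P3), we attach the bypass to four alternating arms on either side, making all junctions inside the slot.

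- On the inner side, join $P_1$ and $P_2$ to one open arm, and $P_3$ and $P_4$ to the other. Join $P^*_{23}$ and $P^*_{41}$ to the two closed arms.
- On the outer side, join $P_1$ and $P_4$ to the two open arms, and join $P_2$ to $P_3$. Beyond that junction, join $P^*_{12}$ and $P^*_{34}$ to each other and to one closed arm. Join $P^*_{41}$ to the other closed arm.

Both patterns are planar. The closed path through $P^*_{12}$ and $P^*_{34}$ encloses a pocket containing $P_2$ and $P_3$.

For a set $S$ of slots, let $E_S$ be the following event. The site $o$ is open and each slot in $S$ has a bypass. Each intervening annulus, from $o$ out to radius $L/10$, is crossed by four well separated alternating arms, attached as above. Beyond that radius the open arms are joined to $x$ and $x'$, and the closed arms are joined to each other so as to enclose $x$ but not $x'$. By (P1)–(P3),
$$P(E_S)\ge c\,\pi_1(1,L)^2\,\pi_4(1,L)\,\big(\lambda^{-4+o(1)}\big)^{|S|}.\tag{17}$$

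We also have
$$E[D_r\mid E_S]\le CQ_r,\tag{18}$$
with $C$ independent of $S$ and $\lambda$. Indeed, only boundedly many of the arm events and junctions defining $E_S$ involve $A(r/2,4r)$. Replace them by plain arm events in the parts of their annuli outside $A(r/2,4r)$. The new event contains $E_S$ and is independent of $D_r$. By (P1) and (P3) its probability is at most $CP(E_S)$.

On $E_S$ the network is a ladder. By condition 2 and Menger's theorem, $A'$ has a cut $\{y_1,\dots,y_4\}$ with $y_k\in P_k$. Remove these sites from the cluster. Let $G_j$ consist of the cut together with the components that reach $|z|<4s$. Let $B_j$ consist of $y_2$ and $y_3$ together with the other components in the pocket.

The closed arms ensure that $B_j$ is attached only at $y_2,y_3$, and that $G_j\cup B_j$ is attached to the rest only at $y_1,y_4$. Let $I_j$ be the current through this two-terminal network, and $\mu_j$ the current through $B_j$.

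Let $j^-$ be the predecessor of $j$ in $S$. The closed arms force every path in $G_j$ from $\{y_1,y_2\}$ to $\{y_3,y_4\}$ through $G_{j^-}\cup B_{j^-}$. For the first bypass they force it through $o$, and we call the current there $I_0$. Kirchhoff's law gives $I_j=I_{j^-}+\mu_j$, and the outermost current equals $1$.

Let $R_G$ and $R_B$ be the resistances between $y_2$ and $y_3$ in $G_j$ and in $B_j$. With $B_j$ removed, the voltage between these sites is at most $|I_j|R_G$, by reciprocity and the maximum principle. Thévenin's theorem gives $|\mu_j|\le|I_j|R_G/(R_G+R_B)$, and so
$$|I_{j^-}|\ge|I_j|\,e^{-R_G/R_B}.\tag{19}$$

Every path from $y_2$ to $y_3$ in $B_j$ must go around $P^*_{23}$, so $R_B\ge Q_{\lambda s}/K$ by condition 3. Within $|z|\le4Ks$, each part of the cluster outside $G_j$ lies between two consecutive closed arms and hangs from at most one $y_k$. Hence $R_G$ equals the resistance between $y_2$ and $y_3$ in this box, which is at most $\sum_{r\le Ks}D_r$. Equations (12) and (18) give $E[R_G/R_B\mid E_S]\le C\lambda^{-\zeta}$. By Eq. (19) and Jensen's inequality,
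$$E\big[|I_0|^q\mid E_S\big]\ge e^{-Cq\lambda^{-\zeta}|S|}\ge e^{-C|S|}.$$

The events $E_S$ are disjoint. A slot outside $S$ has at least two crossing clusters. A slot in $S$ has only one, because each of its open crossings passes through $y_1$ or $y_4$, and the bypass joins these sites within the slot.

Some bond at $o$ carries at least $|I_0|/6$. Summing over $S$ and $o$, and using Eq. (17), we find
$$\{\mathcal M_q\}\ge c\,6^{-q}L^2\pi_4(1,L)\,(1+u)^J,\qquad u=\lambda^{-4+o(1)}>0 .$$
Consequently
$$\liminf_{L\to\infty}\frac{\ln\{\mathcal M_q\}}{\ln L}-\frac34\ \ge\ \frac{\ln(1+u)}{\ln(2^{10}\lambda)}.\tag{20}$$
The right side is positive for every $q$ and equals $q^{-4/\zeta+o(1)}$ as $q\to\infty$. Together with Eq. (16), this proves (II) with $\theta=4/\zeta$.

***Scaling of the moments.***—We first show that
$$\{R^l\}=L^{l\zeta+o(1)}.\tag{21}$$
For connected terminals, $R$ is at most the sum of the $D$'s of boundedly many boxes of side comparable to $L$. It is also at least $\rho(r)$, centered at $x$, for every power of two $r$ between $L^{1-\epsilon}$ and $L/4$. Arguing as for Eq. (13), $R$ lies outside $[L^{\zeta-3\epsilon},L^{\zeta+\epsilon}]$ with probability smaller than any power of $L$. Since $R\le CL^2$ and the conditioning costs only a power of $L$, Eq. (21) follows. In particular $\zeta=\phi/\nu$, which completes Eq. (6).

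To prove (III) we use the method of Brascamp, Lieb and Lebowitz [17]. The Brascamp–Lieb inequality says that multiplying a Gaussian measure by a log-concave function does not increase the centered even moments of linear observables. Thus
$$\langle\vartheta_{x,x'}^{2l}\rangle\le(2l-1)!!\,(TR/c)^l.$$
Applied to the two ends of a bond, the same inequality gives $\langle U''(\vartheta_b)\rangle\le C'$.

Let $Z=\sum_bi_bU'(\vartheta_b)$. Integration by parts along the direction $i$ gives
$$\langle\vartheta_{x,x'}Z\rangle=TR,\qquad \langle Z^2\rangle=T\sum_bi_b^2\langle U''(\vartheta_b)\rangle\le C'TR .$$
The Cauchy–Schwarz and Jensen inequalities now yield $\langle\vartheta_{x,x'}^{2l}\rangle\ge(TR/C')^l$. Equation (21) proves (III).

The finite sample matters here. On the infinite lattice, two fixed terminals are connected only through distance $r$ with probability $r^{-5/4+o(1)}$. Apart from a negligible event, their resistance is then at least $r^{\zeta-o(1)}$. As $2\zeta>5/4$, the averaged moments with $l\ge2$ are infinite.

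***Comparison to the $\varepsilon$ expansion.***—The argument in this section is heuristic and is not used above. Let $\lambda^{-X_k}$ be the probability that $k$ distinct clusters cross a shell of aspect ratio $\lambda$. A bypass needs four such clusters instead of two, and it diverts a fraction $\lambda^{-\phi/\nu}$ of the current. This suggests that in every dimension below six
$$\theta=(X_4-X_2)\,\nu/\phi .\tag{22}$$

To first order in $\varepsilon$, the known exponents are
$$X_1=\frac\beta\nu=2-\frac{11}{21}\varepsilon,\qquad X_2=d-\frac1\nu=4-\frac{16}{21}\varepsilon,\qquad \frac\phi\nu=2-\frac4{21}\varepsilon .$$
One-loop diagrams couple the clusters in pairs, so $X_4=4X_1+6(X_2-2X_1)=8-\frac8{21}\varepsilon$. Equation (22) then gives $\theta=2+\frac8{21}\varepsilon$.

At large $l$, the two-loop result of Refs. [3,5] reads
$$\psi_l-1=\frac{\varepsilon}{7(l+1)(2l+1)}\Big[1-\frac{8}{21}\,\varepsilon\,\big(\ln l+O(1)\big)\Big]+O(\varepsilon^3).$$
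Both the power $l^{-2}$ and the coefficient of the logarithm agree with Eq. (22). The relation also predicts the leading logarithm at every higher order. At three loops it is $\frac{16}{3087}\,\varepsilon^3l^{-2}\ln^2l$.

***Concluding remarks.***—We have proved that the current distribution on critical clusters of the triangular lattice is multifractal. The same holds for the low-temperature cumulants of every generic system of the form (1). Both spectra approach the value for singly connected bonds as the power $l^{-4\nu/\phi}$. For uniformly convex bond energies on this lattice, Eq. (7) settles the question about the moments raised in Ref. [3].

Several points remain open. We have proved $\chi_l=\psi_l$ only for $l\le3$, and the existence of the limits in Eq. (3) only for $l=1$. Our results on the cumulants concern the limit $T\to0$. For the cosine potential the upper bound in Eq. (5) holds and $\chi_2=\psi_2$, but we have not shown that this particular potential is generic. Finally, Eq. (22) is a conjecture for $d>2$, which a three-loop calculation could test.

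---

[1] R. Rammal, C. Tannous, P. Breton, and A.-M. S. Tremblay, Phys. Rev. Lett. **54**, 1718 (1985).

[2] L. de Arcangelis, S. Redner, and A. Coniglio, Phys. Rev. B **31**, 4725 (1985).

[3] O. Stenull, *Multifractality in a broad class of disordered systems*, arXiv preprint (September 2004).

[4] Y. Park, A. B. Harris, and T. C. Lubensky, Phys. Rev. B **35**, 5048 (1987).

[5] O. Stenull and H. K. Janssen, Europhys. Lett. **51**, 539 (2000); arXiv:cond-mat/0007129.

[6] A. B. Harris and T. C. Lubensky, Phys. Rev. B **35**, 6964 (1987).

[7] R. Blumenfeld, Y. Meir, A. Aharony, and A. B. Harris, Phys. Rev. B **35**, 3524 (1987).

[8] A. Coniglio, Phys. Rev. Lett. **46**, 250 (1981).

[9] I. Đanković, M. Markering, J. Miller, and Y. Yuan, *The scaling limit of random walk and the intrinsic metric on planar critical percolation*, arXiv:2604.14122.

[10] P. Grassberger, Physica A **262**, 251 (1999).

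[11] A. Aharony, Phys. Rev. Lett. **58**, 2726 (1987); D. Stroud and P. M. Hui, Phys. Rev. B **37**, 8719 (1988).

[12] H. Kesten, Commun. Math. Phys. **109**, 109 (1987); P. Nolin, Electron. J. Probab. **13**, 1562 (2008), Sec. 4.

[13] S. Smirnov and W. Werner, Math. Res. Lett. **8**, 729 (2001).

[14] V. Beffara and P. Nolin, Ann. Probab. **39**, 1286 (2011).

[15] H. P. Rosenthal, Israel J. Math. **8**, 273 (1970).

[16] M. Damron and A. Sapozhnikov, Probab. Theory Relat. Fields **150**, 257 (2011).

[17] H. J. Brascamp, E. H. Lieb, and J. L. Lebowitz, Bull. Int. Statist. Inst. **46**, 393 (1975); H. J. Brascamp and E. H. Lieb, J. Funct. Anal. **22**, 366 (1976).
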